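# The inverse spectral problem for one-dimensional Dirac and Schrödinger operators with singular endpoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which measures are spectral measures, and which functions are Weyl functions, in singular Weyl–Titchmarsh–Kodaira theory. A locally finite measure is the spectral measure of a Dirac operator if and only if the gaps of its support have bounded length. It is the spectral measure of a Schrödinger operator if and only if the distance from $\lambda$ to its support is $O(\sqrt\lambda)$ as $\lambda\to+\infty$. We also give an exact criterion for each prescribed interval, and determine which self-adjoint operators are unitarily equivalent to operators of either kind.

## 1. Introduction and results

Let $I=(a,b)$ have length $L\in(0,\infty]$. We treat two cases together:

$$
\text{(D)}\quad J\frac{d}{dx}+Q(x),\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix};
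\qquad\qquad
\text{(S)}\quad -\frac{d^2}{dx^2}+q(x).
$$

Here $Q$ is real symmetric, $q$ is real, and both are locally integrable in $I$. Nothing is assumed at the endpoints. An *operator on $I$* is a self-adjoint realization $H$ with separated boundary conditions.

We recall singular Weyl–Titchmarsh–Kodaira theory [4, 9, 13]. The restriction of $H$ to $(a,c)$ has discrete spectrum if and only if there is a real entire solution $\Phi(z,x)$, nontrivial for every $z$, which lies in the domain of $H$ near $a$. There is then a second real entire solution $\Theta$ with Wronskian one. The *singular Weyl function* $M$ is defined by requiring that $\Theta+M\Phi$ lie in the domain near $b$.

Stieltjes inversion of $M$ gives the *spectral measure* $\rho$. Integration against $\Phi$ is a unitary map onto $L^2(\rho)$ which takes $H$ to the multiplication operator $\mathsf M_\rho$. Replacing $\Phi$ by $e^h\Phi$, with $h$ real entire, replaces $\rho$ by $e^{-2h}\rho$. Changing $\Theta$ adds an arbitrary real entire function to $M$.

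The existence part of the inverse problem asks which $\rho$ and $M$ occur.

### Previous results

With a regular endpoint, Gelfand–Levitan–Krein theory answers this question on the half-line. On a bounded interval it describes the measures for which Parseval's identity holds [8, 16, 20, 21].

With a singular endpoint there are general uniqueness theorems [4, 7, 13], and existence theorems for special singularities such as radial ones [1, 22]. Beigl, Eckhardt, Kostenko and Teschl [3] used double commutation to identify the generalized Nevanlinna class of radial Dirac Weyl functions. The most general existence theorem I know is due to Langer and Woracek [14]. It realizes measures of power growth by canonical systems, which need not come from Dirac or Schrödinger operators.

Upper bounds on spectral gaps go back to Hartman and Putnam [10]. Various spectral types and essential spectra were constructed in [2, 15, 19]. To my knowledge, even the class of closed sets that occur as spectra had not been determined.

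### New results

For a closed set $\Sigma\subset\mathbb R$ put

$$
s=0,\ \ \Sigma^\sharp=\Sigma\quad\text{in (D)};\qquad
s=1,\ \ \Sigma^\sharp=\{k\in\mathbb R:k^2\in\Sigma\}\quad\text{in (S)}.
$$

Write $\check\nu(t)=\frac1{2\pi}\int e^{-ikt}\,d\nu(k)$, so that Lebesgue measure has transform $\delta$. Consider the quadrature condition

> $(\mathrm Q_L)$ The set $\Sigma^\sharp$ carries a positive tempered measure $\nu$ with $\check\nu-\delta\in W^{s,2}_{\rm loc}(-2L,2L)$.

**Theorem 1.** Consider operators on $I$ with potentials in $L^2_{\rm loc}(I)$. For a nonempty closed set $\Sigma\subset\mathbb R$, the following are equivalent.

- (a) $\Sigma$ satisfies $(\mathrm Q_L)$.
- (b) $\Sigma$ is the spectrum of such an operator.
- (c) Every locally finite positive measure with support $\Sigma$ is the spectral measure of such an operator.
- (d) Every self-adjoint operator on a separable Hilbert space with spectrum $\Sigma$, multiplicity at most two and simple singular part is unitarily equivalent to such an operator.

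Put $d(\Sigma)=\limsup_{|k|\to\infty}\operatorname{dist}(k,\Sigma^\sharp)$.

**Theorem 2.** If $\Sigma$ is the spectrum of an operator on $I$ with potential in $L^1_{\rm loc}(I)$, then $d(\Sigma)\le\pi/L$. Conversely, $(\mathrm Q_L)$ holds if $d(\Sigma)<1/(4L)$ or $d(\Sigma)=0$.

**Corollary 3.** Allow all intervals and all locally integrable potentials.

1. A locally finite positive measure $\rho$ is a spectral measure if and only if $d(\operatorname{supp}\rho)<\infty$.
2. A function $M$, analytic off $\mathbb R$ with $M(\bar z)=\overline{M(z)}$, is a singular Weyl function if and only if, for some such $\rho$ and every $R$, the function $M(z)-\int_{-R}^R\frac{d\rho(\lambda)}{\lambda-z}$ continues analytically across $(-R,R)$.
3. A self-adjoint operator $A$ on a separable Hilbert space is unitarily equivalent to an operator of type (D), respectively (S), if and only if it has multiplicity at most two, its singular part is simple, and $d(\sigma(A))<\infty$.

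On a prescribed unbounded interval the same statements hold with $d=0$ in place of $d<\infty$.

The corollary follows from the two theorems and two known facts. Singular Weyl functions have the local representation in part 2 [3, Theorem 2.3; 13], and two such functions with the same $\rho$ differ by a real entire function. The multiplicity restrictions in part 3 are Kac's theorem [11].

For example, the primes form the spectrum of a Schrödinger operator if and only if $p_{n+1}-p_n=O(\sqrt{p_n})$.

These are existence results. They do not assert uniqueness, and they do not prescribe the form of the singularities or the growth of $\Phi$ in $z$.

### Method

The difficulty is completeness. Classical theory turns $\nu$ into a potential for which the spectral transform is isometric, but usually not onto. For instance, Lebesgue measure gives the zero potential, whose spectrum on a bounded interval is discrete.

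In Section 4 we move the high-frequency zeros of Schur functions back and forth between the two ends of the interval. This preserves the spectrum, and in the limit both endpoints are limit point in a strong sense. In Section 5 this property allows infinitely many double commutations, which produce the prescribed measure. Section 6 adds multiplicity two.

## 2. Preliminaries

### 2.1. Weyl functions and Schur functions

Write both equations as

$$Ju'+Qu=zPu.$$

In (D), $P=1$, and after an $x$-dependent rotation we always take $Q$ trace-free. In (S), $u=(y,y')^T$, $P=\operatorname{diag}(1,0)$ and $Q=\operatorname{diag}(q,-1)$. The Hilbert space $L^2_P$ has squared norm $\int u^*Pu$. Solutions $u,v$ at parameters $z,w$ satisfy the Lagrange identity $(v^TJu)'=(z-w)v^TPu$.

A Herglotz function $m$ is a *right Weyl function* on $[c,d)$ if, for $z\in\mathbb C_+$, the solution with $u(c)=(1,m(z))^T$ has $\operatorname{Im}(\bar u_1u_2)\ge0$ on $[c,d)$. Equivalently,

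$$\operatorname{Im}z\int_c^d u^*Pu\le \operatorname{Im}m(z).\tag{2.1}$$

Left Weyl functions, with data $(1,-m)^T$, are defined by reflection. If $m_\pm$ are the Weyl functions of an operator $H$ at $c$, put

$$M_1=\frac{-1}{m_++m_-},\qquad M_2=\frac{m_+m_-}{m_++m_-}.$$

These are Herglotz functions, and the measure of $M_1+M_2$ has support $\sigma(H)$.

Let $z=k$ in (D), and $z=E+k^2$ with real $E$ in (S). Associate with $m$ the function

$$\theta(k)=\frac{m-ik^s}{m+ik^s}.$$

A computation gives the analogue of Khrushchev's formula [12]:

$$i\,\frac{1+\theta_+\theta_-}{1-\theta_+\theta_-}=k^sM_1+k^{-s}M_2.\tag{2.2}$$

In (D), call every Herglotz function *admissible*. Then $\theta$ is a Schur function on $\mathbb C_+$, and real meromorphic $m$ correspond to meromorphic inner $\theta$.

In (S), call $m$ *admissible* if it is analytic and negative on $(-\infty,E]$. Then $-1/m$ is a Stieltjes function of $k^2$, so $m/k$ is Herglotz in $k$ and $\theta$ is again a Schur function. Admissible meromorphic $m$ correspond exactly to nonconstant meromorphic inner functions with

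$$\theta(-\bar k)=\overline{\theta(k)},\qquad\theta(0)=1.\tag{2.3}$$

Indeed, for such $\theta$ the Herglotz representation gives $m=\beta k^2+\frac1\pi\int\frac{k^2\,d\nu(\xi)}{\xi^2-k^2}$, where $\beta\ge0$ and $\nu$ has an atom at $0$.

### 2.2. The classes $\mathcal I(\ell)$

For $\theta\in H^\infty(\mathbb C_+)$ write $\theta(k)=\int\check\theta(t)e^{ikt}dt$, where $\check\theta$ is a distribution supported in $[0,\infty)$. For $0<\ell\le\infty$ define

$$\mathcal I(\ell)=\{\theta\in H^\infty:\check\theta\in W^{s,2}_{\rm loc}(-\infty,2\ell)\}.$$

Cutting off $\check\theta$ smoothly shows that $\theta\in\mathcal I(\ell)$ if and only if, for each $\tau<\ell$,

$$\theta=r+e^{2i\tau k}h,\qquad r,h\in H^\infty,\quad (k+i)^sr\in H^2.\tag{2.4}$$

In particular, $\theta\to0$ as $\operatorname{Im}k\to\infty$.

**Lemma 2.1.**

1. $\mathcal I(\ell)\,\mathcal I(\ell')\subset\mathcal I(\ell+\ell')$.
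2. If a finite Blaschke product $A$ divides $\theta\in\mathcal I(\ell)$, then $\theta/A\in\mathcal I(\ell)$.
3. If $\theta\in\mathcal I(\ell)$ and Schur functions $B_n$ tend to $1$ a.e. on $\mathbb R$, then $(\theta B_n)^\vee\to\check\theta$ in $W^{s,2}(0,2\tau)$ for every $\tau<\ell$.

*Proof.* For 1, multiply two decompositions (2.4). For 2, choose a rational $p\in H^\infty$ with $p=O(k^{-2})$ such that $A$ divides $h-p$. Then $A$ divides both summands of $\theta=(r+e^{2i\tau k}p)+e^{2i\tau k}(h-p)$. For 3, apply dominated convergence to $(k+i)^sr(B_n-1)$. ∎

For a Schur function $\theta\not\equiv1$ put $\varphi=(1+\theta)/(1-\theta)$. Its *Clark measure* is $\nu=\lim_{y\downarrow0}\operatorname{Re}\varphi(k+iy)\,dk$.

**Lemma 2.2.** The map $\theta\mapsto\nu$ is a bijection from the Schur functions in $\mathcal I(\ell)$ onto the positive tempered measures with

$$\check\nu=\delta+\gamma\ \text{ on }(-2\ell,2\ell),\qquad\gamma\in W^{s,2}_{\rm loc},\qquad\gamma(0)=0\text{ if }s=1.$$

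On $(0,2\ell)$ one has $\gamma=\sum_{n\ge1}\check\theta^{*n}$.

*Proof.* The Volterra series converges in $W^{s,2}_{\rm loc}(-\infty,2\ell)$, and there $\check\varphi=\delta+2\sum\check\theta^{*n}$. This gives the stated form of $\check\nu$. Injectivity follows from $\varphi(iy)\to1$.

Conversely, let $\nu$ be given. Testing against translates of a nonnegative Schwartz function with small spectrum shows that $\nu$ is translation bounded. Let $\varphi$ be its Herglotz integral, so that $\varphi(iy)=o(y)$, and put $\gamma_+=1_{t>0}\gamma$.

On $(-\infty,2\ell)$ the distribution $\check\varphi-\delta-2\gamma_+$ is supported at $0$. It corresponds to a polynomial that is imaginary on $\mathbb R$ and $o(y)$ at $iy$, hence to an imaginary constant. Subtract this constant from $\varphi$. Then $\theta=(\varphi-1)/(\varphi+1)$ has $\check\theta=-\sum(-\gamma_+)^{*n}$ on $(-\infty,2\ell)$, so $\theta\in\mathcal I(\ell)$. ∎

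### 2.3. The classical local theory

Let the potential be in $L^2(0,\tau)$, and let $\vartheta$ be the solution with $\vartheta(z,0)=(1,0)^T$. We use three classical facts; see [6, 18, 21] for (D) and [8, 16, 20] for (S).

**(K1)** The transform $g\mapsto\int_0^\tau\vartheta^TPg$ maps $L^2_P(0,\tau)$ onto the Paley–Wiener space $PW_\tau$ in the variable $k$. In (S), it maps onto the even part of this space.

**(K2)** This transform is isometric into $L^2(\mu)$ if and only if $\mu$ is the Herglotz measure of $-1/m$ for a right Weyl function $m$ on $[0,\tau)$. Every such $m$ satisfies $m\sim ik^s$ as $z\to i\infty$.

**(K3)** Potentials correspond bijectively to the functions $\gamma\in W^{s,2}(-2\tau,2\tau)$ with $\gamma(-t)=\overline{\gamma(t)}$ for which convolution with $\delta+\gamma$ is strictly positive on $L^2(-\tau,\tau)$. In (S), $\gamma$ is real, $\gamma(0)=0$, and positivity refers to even functions. The potential depends continuously on $\gamma$. A measure on the $k$-axis, normalized so that the free half-line operator has Lebesgue measure, makes the transform isometric exactly when its Fourier transform is $\delta+\gamma$ on $(-2\tau,2\tau)$.

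In (S), measures on the $k$-axis are taken even and "free" means $q=E$. The $L^2$ regularity and continuity in (K3) are read off from the Gelfand–Levitan equation: $q(x)+4\gamma'(2x)$ is a continuous function depending continuously on $\gamma$.

**Proposition 2.3.** An admissible $m$ is a right Weyl function on $[0,\ell)$ for some potential in $L^2_{\rm loc}[0,\ell)$ if and only if $\theta\in\mathcal I(\ell)$. For $\tau<\ell$, the potential in $L^2(0,\tau)$ is determined by $\check\theta\in W^{s,2}(0,2\tau)$ and depends continuously on it.

*Proof.* The normalized measure of $-1/m$ on the $k$-axis is the Clark measure $\nu$ of $-\theta$. Combine Lemma 2.2 with (K2) and (K3), noting that a Herglotz function is determined by its measure and its limit at $i\infty$.

Only strict positivity needs proof. Suppose $\int|f|^2d\nu=0$ for some nonzero $f\in PW_\tau$, and let $\tau<\tau'<\ell$. The same then holds for $f(k)\cos\xi k$ with $0<\xi<\tau'-\tau$. This gives an infinite-dimensional null space, whereas the quadratic form on $PW_{\tau'}$ is the identity plus a compact operator. ∎

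## 3. The quadrature condition

### Proof of Theorem 2

As $|k|\to\infty$ along $\mathbb R$, there are solutions $u$ asymptotic to free plane waves, locally uniformly in $I$. Use $\chi u$, with $\chi\in C_c^\infty(I)$, as an approximate eigenfunction. In (D) this gives $\operatorname{dist}(k,\Sigma)\le\|\chi'\|/\|\chi\|+o(1)$. In (S) it gives $\operatorname{dist}(k^2,\Sigma)\le(2\|\chi'\|/\|\chi\|+o(1))|k|$. The infimum of $\|\chi'\|/\|\chi\|$ is $\pi/L$, so $d(\Sigma)\le\pi/L$.

For the converse we use a standard duality argument for positive quadrature; compare [17]. Let $d(\Sigma)<d'<1/(4L)$. Add a compact interval to $\Sigma^\sharp$ so that every real point is within $d'$ of the enlarged set. Let $p$ be a nearest-point map onto that set, and let $\nu_0$ be the image of Lebesgue measure under $p$. For real Schwartz functions $f$ with spectrum in $(-2L,2L)$, Bernstein's inequality gives

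$$\|f-f\circ p\|_1\le d'\|f'\|_1\le\beta\|f\|_1,\qquad\beta=2Ld'<\tfrac12 .$$

Hence

$$\Big|\int f\,dk-\int f\,d\nu_0\Big|\le\frac{\beta}{1-\beta}\,\|f\|_{L^1(\nu_0)}.$$

By Hahn–Banach there is a real $h$ with $\|h\|_\infty<1$ such that $(1+h)\nu_0$ has Fourier transform $\delta$ on $(-2L,2L)$. Removing its part on the added interval changes the transform by a smooth function. This proves $(\mathrm Q_L)$.

Finally let $d(\Sigma)=0$ and $L=\infty$. For each $j$ we have a positive measure $\nu_j$ on $\Sigma^\sharp\cup[-R_j,R_j]$ with $\check\nu_j=\delta$ on $(-2j,2j)$. Take a smooth nonnegative dyadic partition of unity $\chi(2^{-n}k)$. For fixed $j$, the transform of $\chi(2^{-n}k)(\nu_j-dk)$ is $O(4^{-n})$ in $C^1[-j,j]$. This holds because $\check\nu_j-\delta$ is tempered and vanishes on $(-2j,2j)$. Therefore $\sum_{n\ge n_0}\chi(2^{-n}k)\nu_{j(n)}$ satisfies $(\mathrm Q_\infty)$ if $n_0$ is large and $j(n)\to\infty$ slowly enough. ∎

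### Proof of (b) ⇒ (a)

Fix $c\in I$. In (D), Proposition 2.3 and Lemma 2.1 give $\theta_+\theta_-\in\mathcal I(L)$. By (2.2) its Clark measure is carried by $\Sigma$. Lemma 2.2 gives $(\mathrm Q_L)$.

In (S) the operator need not be semibounded, so we argue directly. Take $E=0$ and $\varphi=(1+\theta_+\theta_-)/(1-\theta_+\theta_-)$ in the first quadrant. By (2.2), the boundary values of $\operatorname{Re}\varphi$ on $[1,\infty)$ form a positive tempered measure $\nu_+$ carried by $\Sigma^\sharp$.

Choose $c_-<c<c_+$ in $I$ and put $\ell=c_+-c_-$. Let $\Omega=\{\operatorname{Re}k\ge\operatorname{Im}k\ge y_0\}$, with horizontal boundary ray $\Gamma$. Let $\theta_\pm^*$ be the functions $\theta_\pm$ formed at $c_\pm$. They are bounded by $4$ in $\Omega$, since $\operatorname{Im}(m+ik)\ge|k|/\sqrt2$ there.

Write $y=A+B$ and $y'=ik(A-B)$, so that $\theta_+=-B/A$. Then

$$A'=ikA+\frac{q}{2ik}(A+B),\qquad B'=-ikB-\frac q{2ik}(A+B).$$

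Iterate once for $k\in\Gamma$. The off-diagonal entries of the transfer matrix are $k^{-1}$ times Fourier transforms of $L^2$ functions, and the remainder is $O(k^{-2})$. Applying this on both sides of $c$ gives

$$\theta_+\theta_-=\psi+r,\qquad\psi=e^{2i\ell k}\Big(1+\frac\beta k\Big)\theta_+^*\theta_-^*,\qquad kr\in L^2(\Gamma)\cap L^\infty(\Gamma).$$

The constant $\beta$ depends only on $\int_{c_-}^{c_+}q$. Choose $y_0$ so large that $|\psi|\le\frac12$ in $\Omega$. Then

$$\varphi=1+\frac{2\psi}{1-\psi}+r_1,\qquad kr_1\in L^2(\Gamma).$$

By Cauchy's theorem, as distributions and modulo smooth functions,

$$4\pi\check\nu_+(t)=\int_\Gamma\varphi e^{-ikt}dk+\overline{\int_\Gamma\varphi e^{ikt}dk}.$$

The term $1$ contributes the transform of Lebesgue measure on a half-line. The term $r_1$ contributes a $W^{1,2}_{\rm loc}$ function. The middle term is analytic and $O(e^{-2\ell\operatorname{Im}k})$ in $\Omega$. Rotating $\Gamma$ to the other boundary ray shows that its contribution is smooth for $|t|<2\ell$. Since $\ell<L$ is arbitrary, $\nu_+$ plus its reflection satisfies $(\mathrm Q_L)$. ∎

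The implications (c) ⇒ (b) and (d) ⇒ (b) are immediate. From now on we assume $(\mathrm Q_L)$.

## 4. An operator with discrete spectrum inside $\Sigma$

Fix $c\in I$, and let $Y(z,x)$ be the fundamental matrix with $Y(z,c)=1$. For compactly supported $g\in L^2_P$ define its *vector transform*

$$G(z)=\int Y(z,x)^TPg(x)\,dx\in\mathbb C^2.$$

Call $g$ an *$N$-witness* if

$$\|g\|<1/N,\qquad\|G\|_{C^1[-N,N]}<1/N,\qquad|G(i)|>1.$$

It is a *right* or *left* witness if it is supported on that side of $c$. A witness remains one under sufficiently small $L^2$ changes of the potential on an interval containing $c$ and its support.

Suppose that $g_N$ are supported to the right of $c$, with $\|g_N\|\to0$ and $\inf|G_N(i)|>0$. Let $\psi$ be a nontrivial solution at $z=i$ that is square integrable near $b$. Then $\psi(c)^TG_N(i)\to0$. Consequently, every solution $u$ at $z=i$ independent of $\psi$ satisfies

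$$\liminf_N\Big|\int u^TPg_N\Big|>0.\tag{4.1}$$

In particular, $b$ is in the limit point case. The same applies on the left.

**Proposition 4.1.** There is an operator $H_0$ on $I$ with potential in $L^2_{\rm loc}(I)$ whose spectrum is discrete and contained in $\Sigma$, and which has left and right $N$-witnesses for every $N$.

The construction passes through problems with energy-dependent boundary conditions. A *system* on an open interval consists of an $L^2_{\rm loc}$ potential and two real entire solutions $u_\pm(z,x)$, nontrivial for every $z$, such that $m_\pm=\pm u_{\pm,2}/u_{\pm,1}$ are Herglotz functions at each $x$.

In (S) we also require that $m_\pm$ have only finitely many negative poles. This condition does not depend on $x$. Indeed, by Sturm comparison the change of the Prüfer angle over a compact interval is bounded uniformly in $z\le0$. The asymptotics in (K2) then force $m_\pm(z)\to-\infty$ as $z\to-\infty$. So at any given interior point both functions are admissible for all sufficiently negative $E$.

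The *spectrum* of a system is the zero set of the Wronskian $u_-^TJu_+$. In the variable $k$ it is

$$\{k\in\mathbb R:\theta_+(k)\theta_-(k)=1\},\quad\text{with }k=0\text{ omitted in (S)}.\tag{4.2}$$

A system is *polynomial* at a finite endpoint if the potential is square integrable near that endpoint and the corresponding solution has polynomial data there. The corresponding solution is $u_-$ on the left and $u_+$ on the right.

**Lemma 4.2 (surgery).** Let a system on $(a_0,b_0)$, with $b_0-a_0=L$, be polynomial at $b_0$. Let

$$a_0<t<c<b_0<b'<t+L,$$

and fix $N$. There are systems on $(t,t+L)$ that are polynomial at $t$, have the same spectrum, and have a right $N$-witness supported in $[c,b']$. Their potentials can be taken arbitrarily close to the original one in $L^2_{\rm loc}[t,b_0)$.

*Proof.* Form $m_\pm$ and $\theta_\pm$ at $t$. By Proposition 2.3, $\theta_-\in\mathcal I(t-a_0)$ and $\theta_+\in\mathcal I(b_0-t)$. Write $u=u_+$. We use the hypothesis at $b_0$ only through the following consequence:

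> $(*)$ The components of $u(z,t)$ have exponential type at most $b_0-t$ in $k$ and are polynomially bounded for real $k$.

*Step 1: we may assume that $\theta_-$ is a Blaschke product.* Being meromorphic and inner, it could otherwise only contain a factor $e^{2i\tau k}$ with $\tau>0$.

In (S), such a factor forces $q=E$ on a left neighbourhood of $t$, by the uniqueness in Proposition 2.3. We avoid it by changing $E$.

In (D), suppose that such a factor is present. The inner function $\theta_+\theta_-$ is not a finite Blaschke product, so it equals $1$ at some real $\lambda$. After a constant rotation of $\mathbb C^2$, which does not affect the statement, both $m_\pm$ have a pole at $\lambda$. Replace them by

$$m_\pm(z)\pm\frac{\alpha}{\lambda-z}$$

with small $\alpha>0$. These are still Herglotz functions. Their poles and their sum are unchanged, so the spectrum is unchanged, and $(*)$ persists. By Lemma 2.2 and Proposition 2.3 they define a system on the same interval, whose potential tends to the old one in $L^2_{\rm loc}$ as $\alpha\to0$. Now $|\theta_-(iy)|\asymp1/y$, so there is no exponential factor.

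*Step 2: moving the zeros.* The function $\theta_-$ has infinitely many zeros $k_j$, since it tends to $0$ at $i\infty$. Write

$$\theta_-=A_nB_n,\qquad B_n(k)=\prod_{|k_j|>n}\frac{1-k/k_j}{1-k/\bar k_j}.$$

Here $A_n$ is a finite Blaschke product, nonconstant for large $n$, and $B_n\to1$ locally uniformly in $\mathbb C$. Make the replacement

$$(\theta_-,\theta_+)\longmapsto(A_n,\ \theta_+B_n).$$

In (S) both new functions satisfy (2.3).

By Lemma 2.1, $B_n\in\mathcal I(t-a_0)$, and hence $\theta_+B_n\in\mathcal I(L)$. Proposition 2.3 gives a potential $Q_n$ on $[t,t+L)$ with a right Weyl function $m_n$ corresponding to $\theta_+B_n$. The function $A_n$ gives polynomial data for $u_-$ at $t$. We obtain a system on $(t,t+L)$, and (4.2) shows that its spectrum is unchanged. By Lemma 2.1(3) and Proposition 2.3, $Q_n\to Q$ in $L^2_{\rm loc}[t,b_0)$. Also $m_n\to m_+$ locally uniformly in $\mathbb C_+$.

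*Step 3: the witness.* Choose an entire function $\chi(z)$ with $\chi(i)\ne0$ that has exponential type at most $b'-b_0$ in $k$ and decreases rapidly for real $k$. For large $j$, the function $f(z)=j^{-2}(1-z^2/N^2)^j\chi(z)$ satisfies

$$\|f\,u(\cdot,c)\|_{C^1[-N,N]}<1/N,\qquad|f(i)u(i,c)|>1.\tag{4.3}$$

Fix this $f$. For the moment use the base point $t$ and the potential $Q_n$, and write $u_1,u_2$ for the components of $u(z,t)$. By $(*)$ and (K1), there is $g_n\in L^2_P(t,b')$ whose vector transform $G_n$ has first component $fu_2$.

Let $\mu_n$ and $\mu$ be the measures of $-1/m_n$ and $-1/m_+=-u_1/u_2$. Then $\mu_n\to\mu$ vaguely, and $\int(1+\lambda^2)^{-1}d\mu_n$ is bounded. In (S) all these measures are carried by $[E,\infty)$. Since $fu_2$ decreases rapidly for real $k$, (K2) gives

$$\|g_n\|^2=\int|fu_2|^2d\mu_n\longrightarrow\int|fu_2|^2d\mu=0.$$

Pair $g_n$ with the solution having data $(1/m_n,1)^T$ at $t$. By (2.1), for nonreal $z$,

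$$\Big|\frac{fu_2}{m_n}+G_{n,2}\Big|\le\|g_n\|\Big(\frac{\operatorname{Im}(-1/m_n)}{\operatorname{Im}z}\Big)^{1/2}.$$

Thus $G_{n,2}\to-fu_1$ off $\mathbb R$, and $|G_{n,2}(z)|\le C_R/|\operatorname{Im}z|$ for $|z|\le R$. The maximum principle for $(z^2-R^2)G_{n,2}$ gives local boundedness in $\mathbb C$. Therefore $G_n\to-fJu(\cdot,t)$ locally uniformly in $\mathbb C$.

Now move the base point to $c$. Since $Y^TJY=J$ and $Q_n\to Q$ on $[t,c]$, the limit becomes $-fJu(\cdot,c)$. Deleting the part of $g_n$ on $[t,c]$ does not change this limit, because $\|g_n\|\to0$. By (4.3), what remains is an $N$-witness for large $n$. ∎

*Proof of Proposition 4.1.* We first make the measure $\nu$ in $(\mathrm Q_L)$ discrete. Take a locally finite partition of $\mathbb R$ into intervals $\Delta$ so short that

$$\sum_\Delta|\Delta|\,\nu(\Delta)\sup_{k\in\Delta}(1+|k|)<\infty.$$

Move the mass of each interval to one point of $\Sigma^\sharp$ in it. This changes $\check\nu$ by a $C^1$ function.

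In (S), take $E=0$ and symmetrize $\nu$. Its total mass is infinite, so removing a finite part makes $\gamma(0)<0$, where $\gamma=\check\nu-\delta$. Then add an atom at $0$ to make $\gamma(0)=0$.

Lemma 2.2 gives a meromorphic inner $\theta\in\mathcal I(L)$ with Clark measure $\nu$. In (S) it satisfies (2.3).

Choose points $t_{2j}\downarrow a$ and $t_{2j+1}\uparrow b$ in $I$, strictly monotonically, with $t_0<c<t_1$. Let $I_j$ be the interval of length $L$ that contains $c$ and has $t_j$ as an endpoint. By Proposition 2.3, the data $\theta_+=\theta$ and $u_-=(0,1)^T$ at $t_0$ define a system $\mathcal S_0$ on $I_0$. It is polynomial at $t_0$, and its spectrum is a closed discrete set $\Sigma_0\subset\Sigma$.

Let $I_j'$ be the open interval between $t_j$ and $t_{j+1}$. These intervals increase to $I$. Given $\mathcal S_j$, apply Lemma 4.2 or its mirror image with $t=t_{j+1}$ and with $b'$ strictly between $t_j$ and $t_{j+2}$. We obtain a system $\mathcal S_{j+1}$ on $I_{j+1}$, polynomial at $t_{j+1}$, with these properties:

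- its spectrum is $\Sigma_0$;
- its potential is as close as we wish to that of $\mathcal S_j$ in $L^2_{\rm loc}(I_j')$;
- it has a $(j+1)$-witness on the side of $t_j$, compactly supported in $I_{j+1}'$.

Make the successive changes so small that the potentials converge in $L^2_{\rm loc}(I)$ and every witness survives in the limit. By (4.1) the limiting potential is limit point at both ends, so it defines an operator $H_0$.

The functions $m_\pm$ of $\mathcal S_j$ at $c$ satisfy (2.1) on intervals exhausting the two halves of $I$. Every subsequential limit therefore lies in all Weyl discs of the limiting potential. Hence they converge to the Weyl functions of $H_0$. The Herglotz functions $M_1+M_2$ converge too. Their measures are carried by $\Sigma_0$, so $\sigma(H_0)\subset\Sigma_0$. ∎

## 5. Prescribing the spectral measure

### 5.1. Infinite double commutation

In this subsection $H_0$ is any operator on $I$ with a real entire solution $\Phi_0$ and spectral measure $\rho_0$ as in Section 1. Write

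$$[f,g]_x=\int_a^xf^TPg,\qquad\mathfrak H_x=L^2_P(a,x),\qquad\hat g(z)=[\Phi_0(z),g]_b .$$

Matrix arguments are treated columnwise. Let $\mathcal X_0$ be the Fréchet space of continuous real kernels $K(x,y)=K(y,x)^T$ on $I^2$ with the seminorms

$$\|PKP\|_{L^2((a,d)^2)}+\sup_{x\in[d',d]}\|PK(\cdot,x)\|_{L^2(a,d)}+\sup_{[d',d]^2}|K|,\qquad a<d'<d<b.$$

The kernel $K_\lambda(x,y)=\Phi_0(\lambda,x)\Phi_0(\lambda,y)^T$ depends continuously on $\lambda$ in $\mathcal X_0$. Integrals against $\rho-\rho_0$ will mean sums of integrals over a fixed locally finite partition of $\mathbb R$ into bounded intervals.

**Proposition 5.1.** Let $\rho$ be a locally finite positive measure with $\operatorname{supp}\rho\supset\operatorname{supp}\rho_0$. Suppose that $K=\int K_\lambda\,d(\rho-\rho_0)$ converges in $\mathcal X_0$. Suppose also that there are $g_N\in L_P^2$, each vanishing near $b$, with

$$\int|\hat g_N|^2d\rho\to0,\qquad\liminf|\hat g_N(i)|>0.$$

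Then $\rho$ is the spectral measure of an operator $H$ on $I$ that is limit point at $b$. Its potential differs from that of $H_0$ by a continuous function.

*Proof.* Let $\mathcal K_x$ be the Hilbert–Schmidt operator on $\mathfrak H_x$ with kernel $KP$. Parseval's identity for $H_0$ gives

$$\langle(1+\mathcal K_x)g,g\rangle=\int|\hat g|^2d\rho.\tag{5.1}$$

If this vanishes, then $\hat g=0$ on $\operatorname{supp}\rho_0$, so $g=0$. Hence $R_x=(1+\mathcal K_x)^{-1}$ exists and is positive. It is uniformly bounded for $x\le d<b$, since $\mathcal K_x$ is a compression of $\mathcal K_d$. Define

$$
\begin{aligned}
(Tg)(x)&=g(x)-[K(\cdot,x),R_xg]_x,&\Phi&=T\Phi_0,\\
D(x)&=K(x,x)-[K(\cdot,x),R_xK(\cdot,x)]_x,\quad&Q&=Q_0+JDP-PDJ .
\end{aligned}
$$

We claim that

$$[Tf,Tg]_x=[f,R_xg]_x,\tag{5.2}$$

$$\Phi(w,x)^TJ\Phi(z,x)=(z-w)[\Phi_0(w),R_x\Phi_0(z)]_x.\tag{5.3}$$

We also claim that

$$Jy'+Q_0y=zPy+Pg\quad\Longrightarrow\quad J(Ty)'+QTy=zPTy+PTg,\tag{5.4}$$

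provided that $(y,g)=(\Phi_0(z),0)$ or both functions vanish near $a$.

First let the signed measure be a finite sum $\sum\alpha_j\delta_{\lambda_j}$ with $\alpha_j\neq0$. This is the double commutation method [3, 23]. Let $V$ have columns $\Phi_0(\lambda_j)$, and put

$$\Lambda=\operatorname{diag}(\lambda_j),\quad C=\operatorname{diag}(\alpha_j^{-1})+[V,V]_x,\quad U=VC^{-1},\quad v_g=[V,g]_x.$$

Then

$$Tg=g-Uv_g,\qquad D=UV^T,\qquad[f,R_xg]_x=[f,g]_x-v_f^TC^{-1}v_g.$$

Differentiating the last formula proves (5.2). The Lagrange identity gives

$$V^TJV=C\Lambda-\Lambda C,\qquad V^TJy=(z-\Lambda)v_y+v_g.$$

These relations give (5.3) on expanding its left side. The first one also gives $JU'+QU=PU\Lambda$. Hence

$$J(Ty)'+QTy=zPy+Pg-PU(V^TJy+\Lambda v_y)=zPTy+PTg.$$

In (S), differentiation also gives $D_{11}'=2D_{12}-D_{11}^2$.

In general, $K$ is a limit in $\mathcal X_0$ of such finite sums. For fixed $d<b$ the corresponding inverses eventually exist and converge to $R_x$, uniformly in $x\le d$. Thus $D$ and $Tg-g$ converge locally uniformly in $(a,d]$. All the identities pass to the limit in integrated form. For (5.2), first pass to the limit on $[x',x]$ and then let $x'\to a$.

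In (D), $Q-Q_0$ is continuous, symmetric and trace-free. In (S), the new system is the Schrödinger equation with $q=q_0-2D_{11}'$, written for the vector $(y,y'+D_{11}y)^T$.

By (5.2) and (5.3), the real entire solution $\Phi$ is nontrivial and square integrable near $a$, and its Wronskians vanish at $a$. If $g_N\in\mathfrak H_x$, the Cauchy–Schwarz inequality, (5.1) and (5.2) give

$$|\hat g_N(i)|^2\le\langle R_x\Phi_0(i),\Phi_0(i)\rangle\,\langle(1+\mathcal K_x)g_N,g_N\rangle=\|\Phi(i)\|_{\mathfrak H_x}^2\int|\hat g_N|^2d\rho.$$

So $\Phi(i)\notin L^2_P(I)$, and $b$ is limit point. Let $H$ be the resulting operator, with the boundary condition at $a$ given by $\Phi(0)$ if one is needed. Let $\rho'$ be its spectral measure for $\Phi$.

It remains to show $\rho'=\rho$. By (5.2), $T$ has closed range in $\mathfrak H_x$. The range contains the total family $\{\Phi(w)\}$, so $T$ is onto. The $\Phi$-transform of $Tg\in\mathfrak H_x$ is $[\Phi_0,R_xg]_x$. By (5.1), its squared norm in $L^2(\rho)$ is $\langle R_xg,g\rangle=\|Tg\|^2$. Thus the $\Phi$-transform $\mathcal U$ is an isometry into $L^2(\rho)$.

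On functions in the domain of $H$ that vanish near $b$, we have $\mathcal UH=\mathsf M_\rho\mathcal U$. These functions form a core, so $\mathcal U$ intertwines the resolvents. Consequently $|\mathcal Uf|^2d\rho=|\mathcal Uf|^2d\rho'$ for compactly supported $f$, both sides being the spectral measure of $f$. For every $\lambda$ some such $f$ has $\mathcal Uf(\lambda)\ne0$. Hence $\rho=\rho'$. ∎

### 5.2. Choosing the normalization

**Lemma 5.2.** Let $\rho_0,\rho$ be locally finite positive measures such that $\operatorname{supp}\rho_0$ is discrete and contained in $\operatorname{supp}\rho$. Let $\Xi$ be a continuous map from $\mathbb R$ to a Fréchet space. There is a real entire function $h$ such that $\int\Xi\,d(e^h\rho-\rho_0)$ converges and lies in any prescribed neighbourhood of zero.

*Proof.* Choose the partition $(\Delta_j)_{j\ge1}$ with endpoints outside $\operatorname{supp}\rho_0$. Take increasing defining seminorms $p_j$ such that $\{p_1\le1\}$ lies in the prescribed neighbourhood.

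Every atom of $\rho_0$ lies in $\operatorname{supp}\rho$. So a sum $w_0$ of sufficiently narrow nonnegative continuous bumps, normalized to reproduce the masses of the atoms, satisfies

$$p_j\Big(\int_{\Delta_j}\Xi\,d(w_0\rho-\rho_0)\Big)<2^{-j}\quad\text{for all }j.$$

These inequalities persist for all $w$ with $|w-w_0|<\epsilon$, for a suitable positive continuous function $\epsilon$.

Carleman's theorem [5] states that a continuous function on $\mathbb R$ can be approximated by an entire function within any positive continuous error. Apply it to $\log(w_0+\epsilon/2)$, and symmetrize the approximant to make it real. ∎

### Proof of (a) ⇒ (c)

Let $\operatorname{supp}\rho=\Sigma$, and take $H_0$ from Proposition 4.1. Its spectrum is discrete, so $\Phi_0$ exists, and $\rho_0$ has discrete support in $\Sigma$.

For the right witnesses we have $\hat g_N(z)=\Phi_0(z,c)^TG_N(z)$. Thus $\hat g_N\to0$ locally uniformly on $\mathbb R$, and $\liminf|\hat g_N(i)|>0$ by (4.1). Apply Lemma 5.2 to the continuous map

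$$\Xi(\lambda)=\big(K_\lambda,\ (|\hat g_N(\lambda)|^2)_N\big)\in\mathcal X_0\times c_0.\tag{5.5}$$

The kernel integral converges, and

$$\int|\hat g_N|^2e^hd\rho=\|g_N\|^2+o(1)\to0.$$

By Proposition 5.1, $e^h\rho$ is the spectral measure of an operator $H$ for a solution $\Phi$. Then $\rho$ is its spectral measure for $e^{h/2}\Phi$. ∎

## 6. Multiplicity two

### Proof of (a) ⇒ (d)

An operator as in (d) is unitarily equivalent to $\mathsf M_\rho\oplus\mathsf M_{1_Sd\lambda}$, where $\operatorname{supp}\rho=\Sigma$ and $S$ is a Borel set with $1_Sd\lambda\ll\rho$. We construct $H\cong\mathsf M_\rho$ as above, and then transfer part of its absolutely continuous spectrum to the left half of $I$.

*Step 1: retaining the left witnesses.* We claim that $H$ can be chosen to have functions $\tilde g_N$, compactly supported in $(a,c]$, whose vector transforms satisfy

$$\|\tilde g_N\|\to0,\qquad\tilde G_N\to0\text{ locally uniformly on }\mathbb R,\qquad\inf|\tilde G_N(i)|>0.\tag{6.1}$$

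Let $g_N$ be the left witnesses of $H_0$, rescaled so that $|G_N(i)|=1$. Let $y_N(z)$ be the solution of $Jy'+Q_0y=zPy+Pg_N$ that vanishes near $a$. The Lagrange identity gives $Jy_N(z,c)=G_N(z)$ and

$$e_N(\lambda,z):=[\Phi_0(\lambda),y_N(z)]_c=\Phi_0(\lambda,c)^T\,\frac{G_N(z)-G_N(\lambda)}{z-\lambda}.$$

Put $\tilde g_N=1_{(a,c)}Tg_N$. By (5.2), $\|\tilde g_N\|\to0$. By (5.4) and $R_c=1-R_c\mathcal K_c$,

$$\tilde G_N=J(Ty_N)(c)=G_N-J(\mathcal K_cy_N)(c)+J[K(\cdot,c),R_c\mathcal K_cy_N]_c .\tag{6.2}$$

In the space $\mathcal E=\mathbb C^2\oplus\mathfrak H_c$ we have

$$\big((\mathcal K_cy_N)(c),\,\mathcal K_cy_N\big)=\int\big(\Phi_0(\lambda,c),\Phi_0(\lambda)\big)\,e_N(\lambda,z)\,d(e^h\rho-\rho_0)(\lambda).$$

Recall that $G_N\to0$ in $C^1_{\rm loc}(\mathbb R)$. The integrand is therefore a continuous function of $\lambda$ with values in $c_0\big(C([-R,R];\mathcal E)\big)$, for each $R\in\mathbb N$. At $z=i$ it is continuous with values in $\ell^\infty(\mathcal E)$.

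Adjoin these countably many components to (5.5). In Lemma 5.2, make $K$ and the $\ell^\infty$ component small. Then (6.2) gives (6.1). In (S), returning to the coordinates $(y,y')$ multiplies $\tilde G_N$ by a fixed invertible matrix, which preserves (6.1).

*Step 2: a decomposition.* Let $H_\pm$ be the two halves of $H$, with the condition $u_2(c)=0$. Their spectral measures $\mu_\pm$ are the measures of $n_\pm=-1/m_\pm$. We use the standard decomposition (compare [11])

$$H\cong\mathsf M_\omega\oplus\mathsf M_{\mu_+\wedge\mu_-},\qquad\omega=\text{the measure of }\frac{-1}{n_++n_-}.\tag{6.3}$$

To see this, note that $H$ and $H_-\oplus H_+$ extend a common symmetric operator with deficiency indices $(1,1)$ and Weyl function $n_++n_-$. On the closed span of the defect vectors, $H\cong\mathsf M_\omega$. On the orthogonal complement the two operators coincide. In $L^2(\mu_-)\oplus L^2(\mu_+)$ that span is the diagonal copy of $L^2(\mu_-+\mu_+)$. Its complement therefore has simple spectrum of type $\mu_+\wedge\mu_-$.

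*Step 3: the transfer.* The measure $\mu_-$ is discrete. A rank-one perturbation of the resolvent preserves the absolutely continuous part, so $1_Sd\lambda\ll\mu_+^{\rm ac}$. Put

$$\eta=w1_S\,\mu_+^{\rm ac},\qquad\tilde\mu_+=\mu_+-\eta,\qquad\tilde\mu_-=\mu_-+\eta,$$

where $0<w\le\frac12$. Choose $w$ to decay so fast that $\eta$ is finite, $\sup_N|\tilde G_N|^2$ is $\eta$-integrable, and $\sup_{x\in[d',d]}|Y(\lambda,x)|^2$ is $\eta$-integrable for every $[d',d]\subset I$. Here $Y$ is the fundamental matrix for $H$.

Apply Proposition 5.1 to $H_+$ with $\tilde\mu_+$, and to the reflection of $H_-$ with $\tilde\mu_-$. In both cases use the solution $\vartheta$ with $\vartheta(c)=(1,0)^T$. The kernel and support conditions are clear. The required test functions are as follows.

- On the right, $\vartheta(i)\notin L^2_P(c,b)$. This gives compactly supported functions with norm tending to $0$ and transform equal to $1$ at $i$. They work because $\tilde\mu_+\le\mu_+$.
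- On the left, the functions $\tilde g_N$ work, by (6.1), (4.1) and dominated convergence.

The changes of potential are continuous up to $c$ from each side. So the two new potentials join to one in $L^2_{\rm loc}(I)$, which is limit point at both ends. Call its operator $\tilde H$.

In (D) the coordinates at $c$ are unchanged. In (S), $D_{11}(c)$ equals $-\eta(\mathbb R)$ on the right and $+\eta(\mathbb R)$ on the reflected left half. Hence both halves use the same coordinate $u_2=y'-\eta(\mathbb R)y$ at $c$, and (6.3) applies to $\tilde H$ in these coordinates.

Comparing measures and limits at $i\infty$ gives

$$\tilde n_\pm(z)=n_\pm(z)\mp\int\frac{d\eta(\lambda)}{\lambda-z}.$$

Thus $\tilde n_++\tilde n_-=n_++n_-$, and $\omega$ is unchanged. The measure $\tilde\mu_+\wedge\tilde\mu_-$ is equivalent to the sum of the mutually singular measures $\mu_+\wedge\mu_-$ and $1_Sd\lambda$. By (6.3),

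$$\tilde H\cong H\oplus\mathsf M_{1_Sd\lambda}\cong\mathsf M_\rho\oplus\mathsf M_{1_Sd\lambda}.$$

This completes the proof of Theorem 1. ∎
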